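\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{geometry}
\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Gaps between values of a norm]{Gaps between the values of a smooth norm at integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davenport and Lewis conjectured, and G\"otze proved, that the gaps between successive values of an irrational positive definite quadratic form in at least five variables tend to zero.

We settle the same question for the square of an arbitrary smooth norm in at least six variables. The gaps tend to zero unless the square is a multiple of a rational quadratic form, and they decay like a power unless the unit ball is an ellipsoid. This follows from a result on curved hypersurfaces which are not quadrics: the dilate by any large $R$ passes within $R^{-1-\delta}$ of an integer point.
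\end{abstract}

\maketitle

\section{Background}

Davenport and Lewis \cite{DL} conjectured that if $Q$ is a positive definite quadratic form in $d\geq 5$ variables which is not a multiple of a rational form, then its distinct values $0=\lambda_0<\lambda_1<\cdots$ on $\Z^d$ satisfy
\begin{equation}\label{eq:DL}
\lambda_{n+1}-\lambda_n\to 0
\end{equation}
as $n\to\infty$. In this paper we decide when \eqref{eq:DL} holds, for $d\geq 6$, if $Q$ is replaced by the square of any smooth norm. The answer is Theorem \ref{thm:gaps}.

Convexity will play no part, so we work a little more generally. By a \emph{smooth gauge} we mean a function $F$ on $\R^d$ which is positive and $C^\infty$ away from the origin and has $F(rx)=rF(x)$ for $r\geq 0$. From now on $\lambda_n$ denotes the increasing sequence of distinct values of $F^2$ on $\Z^d$. The statement \eqref{eq:DL} then says that the hypersurface $F=R$ passes within $o(1/R)$ of an integer point as $R\to\infty$.

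For quadratic forms the conjecture was proved by Bentkus and G\"otze \cite{BG99} when $d\geq 9$, and by G\"otze \cite{Go} when $d\geq 5$. Both papers show that the lattice remainder
\[
P(R)=\#\{n\in\Z^d:F(n)\leq R\}-R^d\operatorname{vol}\{F\leq 1\}
\]
of an irrational ellipsoid is $o(R^{d-2})$. Buterus, G\"otze, Hille and Margulis \cite{BGHM} obtained effective results for definite and indefinite forms. Their proof bounds theta series by the height functions on lattices which Eskin, Margulis and Mozes \cite{EMM} used for the quantitative Oppenheim conjecture. Bentkus and G\"otze \cite{BG01} also treated certain polynomials of higher degree, close to diagonal ones, in many variables.

When $F=1$ is a general convex hypersurface of positive curvature, Hlawka \cite{Hl} proved that
\begin{equation}\label{eq:remainder}
P(R)\ll R^{d-2+\beta}
\end{equation}
with $\beta=2/(d+1)$. The exponent was lowered by Kr\"atzel and Nowak \cite{KN}, by M\"uller \cite{Mu}, and by Guo \cite{Guo}, who reached
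\[
\beta=\frac{d^2+3d+8}{d^3+d^2+5d+4}\qquad(d\geq 4).
\]
The estimate \eqref{eq:remainder} implies that $\lambda_{n+1}-\lambda_n\ll\lambda_n^{\beta/2}$. So even the conjectured value $\beta=0$ would only show that the gaps are bounded. For norms of this kind with $d\geq 4$, Iosevich, Sawyer and Seeger \cite[Appendix]{ISS} showed that the integer points in a ball of radius $R$ determine $\gg R^2$ distinct distances, which means that the gaps are bounded on average.

The same threshold occurs in the study of rational points near a hypersurface. For denominators up to $X$, Beresnevich \cite{Be} gave lower bounds for the number of rational points within distance $CX^{-2}$, and Huang \cite{Hu} gave an asymptotic formula at distance $X^{-2+\varepsilon}$. These results average over the denominator. For \eqref{eq:DL} one needs distance $o(q^{-2})$ for each large denominator $q$ separately.

\section{Results}

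In both theorems $\delta>0$ is an absolute constant.

\begin{theorem}\label{thm:gaps}
Let $d\geq 6$ and let $F$ be a smooth gauge on $\R^d$.
\begin{enumerate}
\item If the hypersurface $F=1$ is not an ellipsoid, then
\[
\lambda_{n+1}-\lambda_n\ll_F\lambda_n^{-\delta/2}\qquad(n\geq 1).
\]
\item If $F$ is even, and in particular if it is a norm, then $\lambda_{n+1}-\lambda_n\to0$ if and only if $F^2$ is not a real multiple of a quadratic form with rational coefficients.
\end{enumerate}
\end{theorem}

The case of (2) in which $F^2$ is a quadratic form is G\"otze's theorem. Everything else comes from the following local statement. A \emph{quadric} is the zero set of a non-zero polynomial of degree at most two.

\begin{theorem}\label{thm:local}
Let $d\geq6$. Let $\Sigma\subset\R^d$ be a connected smooth hypersurface whose Gaussian curvature does not vanish, and which is not contained in a quadric. Then for every real $R\geq R_0(\Sigma)$ and every $z\in\R^d$, there is a point of $\Z^d$ within distance $R^{-1-\delta}$ of $R\Sigma+z$.
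\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item Theorem \ref{thm:local} shows that for \emph{every} large integer $q$ some point of $q^{-1}\Z^d$ lies within $q^{-2-\delta}$ of $\Sigma$. The principal curvatures may have any signs.
\item Under the hypothesis of Theorem \ref{thm:gaps}(1), $F$ takes $\gg R^{2+\delta}$ distinct values up to $R$. For $d\geq6$ the distance bound of \cite{ISS} can therefore be sharp only for ellipsoids.
\item We fall one dimension short of the range $d\geq 5$ known for quadratic forms. Section \ref{Examples} explains why.
\item The proof gives a small value of $\delta$, which we have not computed.
\end{enumerate}
\end{remark}

\section{Overview of the paper}

Section \ref{Lemmas} contains two kinds of preparation. The first is geometric. We find a point of $\Sigma$ with a rational tangent hyperplane, near which the ratio of two second derivatives of $\Sigma$ changes at a non-zero rate. This is the only use we make of the hypothesis that $\Sigma$ is not a quadric. The second is a mean value estimate for the height of a lattice.

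Section \ref{Proof} proves Theorem \ref{thm:local}. We cut $R\Sigma+z$ by a lattice hyperplane lying at bounded distance from the rational tangent hyperplane. This leaves an inequality
\[
|\Phi(n)-\Phi(p)|\leq R^{-\delta},\qquad n\in\Z^5,
\]
in which $p$ is a real point at distance about $R^{1/2}$ from the point of tangency. We solve it in a box centred at $p$ with four sides of order $\rho=R^{1/3}$ and one of order $M=R^{1/6}$. On this box $\Phi$ is a quadratic polynomial up to a bounded error, and it varies by about $\rho^2$. The method of Davenport and Heilbronn \cite{DH} produces a main term of order
\[
\rho^2M=R^{5/6},
\]
whereas square-root cancellation gives an error of order $(\rho^4M)^{1/2}=R^{3/4}$. The mean value estimate recovers enough of this cancellation to handle the minor arcs.

For a sphere there would be major arcs away from the origin as large as the main term. In our case the Hessian of $\Phi$ has moved by about $R^{-1/2}$ between the point of tangency and $p$. This is much more than $\rho^{-2}$, and with the right choice of $p$ it makes those arcs negligible.

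Section \ref{Deduction} deduces Theorem \ref{thm:gaps}, and Section \ref{Examples} gives examples which show the limits of the results.

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to the nearest integer. Subscripts on $f$, $\psi$ and $\Phi$ denote partial derivatives. Implied constants may depend on $\Sigma$, but not on $R$ or $z$. Those appearing in exponents are absolute.

\section{Preliminary Lemmas}\label{Lemmas}

We begin with a form of the theorem of Pick and Berwald, for which see \cite{NS}. The proof is short, so we include it.

\begin{lemma}\label{lem:Pick}
Let $f$ be smooth on a ball in $\R^m$, where $m\geq2$, with invertible Hessian. Suppose that at each point there are numbers $a_1,\dots,a_m$ such that
\begin{equation}\label{eq:Pick}
f_{ijk}=a_if_{jk}+a_jf_{ik}+a_kf_{ij}\qquad\text{for all }i,j,k.
\end{equation}
Then the graph of $f$ lies in a quadric.
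\end{lemma}

\begin{proof}
Contracting \eqref{eq:Pick} with the inverse Hessian gives $\partial_k\log|\det\nabla^2f|=(m+2)a_k$. Hence $\psi=|\det\nabla^2f|^{-1/(m+2)}$ satisfies
\begin{equation}\label{eq:psi}
\psi f_{ijk}+\psi_if_{jk}+\psi_jf_{ik}+\psi_kf_{ij}=0.
\end{equation}
Apply $\partial_l$, and subtract the same identity with $k$ and $l$ exchanged. What remains is
\[
\psi_{il}f_{jk}+\psi_{jl}f_{ik}=\psi_{ik}f_{jl}+\psi_{jk}f_{il}.
\]
Contracting in $j,k$ shows that $\psi_{il}=\mu f_{il}$ for a smooth function $\mu$. Another differentiation gives $\mu_kf_{il}=\mu_if_{kl}$, and contracting in $i,l$ gives $(m-1)\mu_k=0$. So $\mu$ is constant and $\psi=\mu f+\ell$ with $\ell$ affine.

Now \eqref{eq:psi} says that all third derivatives of $\frac12\mu f^2+\ell f$ vanish. This function is therefore a polynomial $g$ of degree at most two, and the graph lies in the set $\frac12\mu y^2+\ell(x)y=g(x)$. The equation is non-trivial because $\psi\neq0$.
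\end{proof}

The next lemma supplies the coordinates in which we work. We regard $\R^5$ as the span of the first five coordinate vectors in $\R^{d-1}$.

\begin{lemma}\label{lem:frame}
Let $\Sigma$ be as in Theorem \ref{thm:local}. There are a point $x_0\in\Sigma$ and linearly independent $v_1,\dots,v_d\in\Z^d$, with $|v_d|=1$, such that near $x_0$ the hypersurface consists of the points
\[
x_0+u_1v_1+\dots+u_{d-1}v_{d-1}+f(u)v_d,
\]
where $f$ is smooth and has the following properties.
\begin{enumerate}
\item We have $f(0)=0$, $\nabla f(0)=0$ and $f_{11}(0)\neq0$.
\item The matrix $G=(f_{ij}(0))_{i,j\leq5}$ and its upper left $4\times4$ block are invertible.
\item Let $w\in\R^5$ be the vector with $w_5=1$ and $(Gw)_i=0$ for $i\leq4$. Then the derivative of $f_{22}/f_{11}$ at $0$ in the direction $w$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
A quadric containing an open piece of $\Sigma$ is irreducible, and so is determined by that piece. Since $\Sigma$ is connected, it has a point no neighbourhood of which lies in a quadric. After permuting coordinates, write such a neighbourhood as the graph of a function $\phi$ on a ball in $\R^{d-1}$. By Lemma \ref{lem:Pick}, the condition \eqref{eq:Pick} fails for $\phi$ on a non-empty set, and this set is open. As $\nabla\phi$ is a local diffeomorphism, the set contains a point at which $\nabla\phi$ is rational. Let $x_0$ be the corresponding point of $\Sigma$, and let $Q$ and $C$ be the symmetric bilinear and trilinear forms given by the second and third derivatives of $\phi$ there. In this proof orthogonality refers to $Q$.

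We claim that there is a vector $\xi$ with $Q(\xi,\xi)\neq0$ such that $C(\xi,\cdot,\cdot)$ is not a multiple of $Q$ on $\xi^\perp$. Suppose that there is none, and take an orthogonal basis $b_i$ with $Q(b_i,b_i)=\epsilon_i=\pm1$. We may subtract from $C$ any form of the shape on the right of \eqref{eq:Pick} without affecting this supposition. We do so to arrange that $C(b_i,\cdot,\cdot)$ vanishes on $b_i^\perp$ for every $i$. The only coefficients of $C$ which survive are $c_i=C(b_i,b_i,b_i)$. For small $s$ put
\[
\xi=b_1+sb_2,\qquad \zeta=s\epsilon_2b_1-\epsilon_1b_2 .
\]
Both $\zeta$ and $b_3$ lie in $\xi^\perp$, and $C(\xi,b_3,b_3)=0$. Hence $0=C(\xi,\zeta,\zeta)=c_1s^2+c_2s$. It follows that $c_1=c_2=0$, and likewise every $c_i$ vanishes. So the original form $C$ satisfied \eqref{eq:Pick}, a contradiction.

Fix such a $\xi$. The space $\xi^\perp$ is non-degenerate and has dimension at least four. For generic $y_1,\dots,y_4\in\xi^\perp$ the Gram matrix is therefore invertible, $Q(y_1,y_1)\neq0$, and
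\begin{equation}\label{eq:open}
C(\xi,y_2,y_2)Q(y_1,y_1)\neq C(\xi,y_1,y_1)Q(y_2,y_2).
\end{equation}
With $y_5=\xi$, the Gram matrix of $y_1,\dots,y_5$ is invertible too. These are open conditions on $y_1,\dots,y_5$, if in \eqref{eq:open} we read $\xi$ as the component of $y_5$ orthogonal to $y_1,\dots,y_4$. We may thus take the $y_i$ rational, and complete them to a rational basis of $\R^{d-1}$. Lift this basis to the tangent hyperplane at $x_0$, which is rational, and multiply by a common denominator to obtain $v_1,\dots,v_{d-1}$. Let $v_d$ be the last coordinate vector. Then (1) and (2) hold, and (3) is \eqref{eq:open}.
\end{proof}

We turn to lattices. Let $\Lambda$ be a lattice in $\R^{10}$. Call a subspace $V$ \emph{rational} if it is spanned by $V\cap\Lambda$, and write $\cov(V)$ for the covolume of $V\cap\Lambda$ in $V$, with $\cov(\{0\})=1$. Put
\[
\alpha_j(\Lambda)=\max_{V\text{ rational},\ \dim V=j}\cov(V)^{-1},\qquad
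\alpha(\Lambda)=\max_{0\leq j\leq10}\alpha_j(\Lambda).
\]

\begin{lemma}\label{lem:height}
The following hold for every lattice $\Lambda\subset\R^{10}$.
\begin{enumerate}
\item If $V$ and $V'$ are rational, then $\cov(V\cap V')\cov(V+V')\leq\cov(V)\cov(V')$.
\item For $T\geq1$ we have $\alpha(\Lambda)\ll\#(\Lambda\cap[-T,T]^{10})\ll T^{10}\alpha(\Lambda)$.
\item If a linear map $J$ and its inverse have bounded norm, then $\alpha(J\Lambda)\asymp\alpha(\Lambda)$.
\end{enumerate}
\end{lemma}

Part (1) is \cite[Lemma 5.6]{EMM}, and (3) is immediate from the definition. Part (2) is standard geometry of numbers: if $\mu_1\leq\dots\leq\mu_{10}$ are the successive minima, then the number of points is $\asymp\prod_i(1+T/\mu_i)$, while $\alpha_j\asymp(\mu_1\cdots\mu_j)^{-1}$ by Minkowski's second theorem.

The proof of our mean value estimate is the argument of Eskin, Margulis and Mozes \cite[Section 5]{EMM}. Sharper estimates of this type appear in \cite{BGHM}. We need a version in which the group is allowed to fix some of the coordinates.

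\begin{lemma}\label{lem:mean}
Let $k\in\{4,5\}$. On pairs $(x,y)\in\R^5\times\R^5$ let
\[
g_r:(x_i,y_i)\mapsto(x_i/r,\,ry_i),\qquad u_s:(x_i,y_i)\mapsto(x_i,\,y_i+sx_i)
\]
for $i\leq k$, any other coordinates being fixed. Then for every lattice $\Lambda$, every $r\geq1$ and every $\varepsilon>0$,
\[
\int_0^1\alpha(g_ru_s\Lambda)^{2/k}\,ds\ll_\varepsilon r^\varepsilon\alpha(\Lambda)^{2/k}.
\]
\end{lemma}

\begin{proof}
We first show that there is an absolute $C_0\geq1$ such that
\begin{equation}\label{eq:vector}
\int_0^1|g_ru_sv|^{-2/k}\,ds\leq C_0|v|^{-2/k}
\end{equation}
for all $r\geq 1$ and all non-zero $v$ in any exterior power of $\R^{10}$. The maps $g_r$ and $u_s$ come from an action of $\mathrm{SL}_2(\R)$, and the eigenvalues of $g_r$ on the exterior powers are at most $r^k$. Each irreducible component is therefore isomorphic to the space of polynomials $p(X)$ of degree at most $m$, for some $0\leq m\leq k$, with
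\[
(g_ru_sp)(X)=r^mp(s+X/r^2).
\]
By passing to the largest component of $v$, it is enough to treat one such polynomial, say $p(X)=c\prod_i(X-z_i)$. The norm of a polynomial of bounded degree is comparable to its Mahler measure. So for $0\leq s\leq 1$,
\[
|g_ru_sp|\asymp r^m|c|\prod_i\max(|s-z_i|,r^{-2})\gg|p|\,\big(r\max(\tau(s),r^{-2})\big)^m,
\]
where $\tau(s)$ is the least of $1$ and the numbers $|s-z_i|$. Since $0\leq 2m/k\leq2$, we obtain
\[
|g_ru_sp|^{-2/k}\ll|p|^{-2/k}\big(1+r^{-2}\max(\tau(s),r^{-2})^{-2}\big).
\]
The last factor has bounded integral, which proves \eqref{eq:vector}.

Fix $T\geq2$ with $T^\varepsilon\geq2C_0$. Let $C_1\geq1$ bound the norms of $(g_Tu_s)^{\pm1}$ on all exterior powers for $0\leq s\leq1$, and write $H_j=\alpha_j^{2/k}$. Let $V$ attain the maximum defining $\alpha_j(\Lambda)$. If every other rational $V'$ of dimension $j$ has $\cov(V')>C_1^2\cov(V)$, then $g_Tu_sV$ attains the maximum for $g_Tu_s\Lambda$, and \eqref{eq:vector} applies. Otherwise Lemma \ref{lem:height}(1) gives $\alpha_j^2\leq C_1^2\alpha_{j-i}\alpha_{j+i}$ at $\Lambda$ for some $i\geq1$. In either case
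\[
\int_0^1H_j(g_Tu_s\Lambda)\,ds\leq C_0H_j(\Lambda)+C_1^2\max_{1\leq i\leq\min(j,10-j)}\sqrt{H_{j-i}(\Lambda)H_{j+i}(\Lambda)},
\]
an empty maximum being zero.

Put $H=\sum_j\gamma^{j(10-j)}H_j$ with $\gamma=1/(11C_1^2)$. The value of $j(10-j)$ exceeds the mean of its values at $j\pm i$ by $i^2$, so $\gamma^{j(10-j)}\sqrt{H_{j-i}H_{j+i}}\leq\gamma H$. Hence
\[
\int_0^1H(g_Tu_s\Lambda)\,ds\leq2C_0H(\Lambda).
\]
We iterate this $n$ times, using
\[
g_Tu_{s_n}\cdots g_Tu_{s_1}=g_{T^n}u_s,\qquad s=s_1+s_2T^{-2}+\dots+s_nT^{2-2n}.
\]
When the $s_i$ are independent and uniform on $[0,1]$, the variable $s$ has density $1$ on $[\frac12,1]$. Therefore
\[
\int_{1/2}^1H(g_{T^n}u_s\Lambda)\,ds\leq(2C_0)^nH(\Lambda)\leq T^{n\varepsilon}H(\Lambda).
\]
The range $[0,\frac12]$ is covered by applying this to $u_{-1/2}\Lambda$. Finally $H\asymp_\varepsilon\alpha^{2/k}$, and Lemma \ref{lem:height}(3) takes us from powers of $T$ to general $r$.
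\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{Proof}

\subsection{Setting up the proof}

Let $\eta>0$ be a sufficiently small absolute constant, and let $R$ be large. We set
\[
\rho=R^{1/3},\quad M=R^{1/6},\quad Y=R^\eta,\quad\delta=\eta/7,\quad A=R^\delta,\quad t_0=R^{-7/12}.
\]
Note that $M^2=\rho$ and $MR^{1/2}=\rho^2$.

Take the coordinates of Lemma \ref{lem:frame} and write $Rx_0+z=\sum_i\theta_iv_i$. After translating $z$ by an integer vector we may assume that $0\leq\theta_i<1$. With $\theta'=(\theta_1,\dots,\theta_{d-1})$, define
\[
\Phi(x)=R\theta_d+R^2f\Big(\frac{x-\theta'}{R}\Big)\qquad(x\in\R^5,\ |x|\ll R^{1/2}).
\]
The point $x_1v_1+\dots+x_5v_5+R^{-1}\Phi(x)v_d$ lies on $R\Sigma+z$. It is therefore enough to find $n\in\Z^5$ in this range for which $\Phi(n)$ is within $1/A$ of $R\Z$. Throughout the range, Taylor's theorem gives
\begin{equation}\label{eq:derivs}
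\nabla\Phi(x)=Gx+O(1),\qquad\nabla^2\Phi(x)=G+O(R^{-1/2}),\qquad\nabla^j\Phi(x)\ll_jR^{2-j}\quad(j\geq3).
\end{equation}
Put $\kappa=(Gw)_5$, which is non-zero because $G$ is invertible.

\begin{lemma}\label{lem:point}
There is a point $p=s_0w$ with $|s_0|\asymp R^{1/2}$ such that $\Phi(p)\in R\Z$, and such that $\omega=\Phi_{22}(p)/\Phi_{11}(p)$ satisfies
\begin{equation}\label{eq:dioph}
\Big|\omega-\frac ab\Big|\gg R^{-1/2}\qquad\text{for all integers $a,b$ with }1\leq|b|\leq R^{1/5}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:derivs}, the derivative of $\Phi(sw)$ is $\kappa s+O(1)$. For a suitable constant $c$, the function $\Phi(sw)$ thus varies by more than $R$ on each of the intervals $\pm[R^{1/2},cR^{1/2}]$. These intervals contain points $s_\pm$ with $\Phi(s_\pm w)\in R\Z$.

Let $\omega_\pm$ be the values of $\Phi_{22}/\Phi_{11}$ at $s_\pm w$. By Lemma \ref{lem:frame}(3), there is a constant $c'\neq0$ with
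\[
\omega_\pm=\frac{f_{22}(0)}{f_{11}(0)}+\frac{c's_\pm}{R}+O\Big(\frac1R\Big).
\]
So $\nu=|\omega_+-\omega_-|\asymp R^{-1/2}$. Suppose that each of $\omega_\pm$ were at distance less than $\nu/2$ from a fraction with denominator at most $R^{1/5}$. The two fractions would be distinct and less than $2\nu$ apart. But distinct fractions of this kind differ by at least $R^{-2/5}$. One of $s_\pm$ therefore has the required property.
\end{proof}

\begin{remark}
Cutting by a lattice hyperplane close to a tangent hyperplane is the greedy step of Bambah and Chowla \cite{BC}. If we took that step twice, we would be left with a quadratic polynomial in $d-2$ variables, which for $d=6$ is one too few for the method of \cite{Go}. In place of the second step we keep about $M$ parallel slices.
\end{remark}

Let $S=\nabla^2\Phi(p)$, and let $S'$ be its upper left $4\times4$ block. By \eqref{eq:derivs}, the matrices $S$ and $S'$ and their inverses are bounded, and $|S_{11}|\asymp1$. Put
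\[
D=\diag(\rho,\rho,\rho,\rho,M),\qquad\Psi(u)=\rho^{-2}\big(\Phi(p+Du)-\Phi(p)\big).
\]
For $u\in[-2,2]^5$, the first four components of $\nabla\Phi(p+Du)$ are $O(\rho)$, and the fifth is $\kappa s_0+O(\rho)$. Together with \eqref{eq:derivs} this gives
\begin{equation}\label{eq:Psi}
\Psi(0)=0,\qquad|\partial_5\Psi|\asymp1,\qquad\nabla^j\Psi\ll_j1\quad(j\geq0).
\end{equation}
Since $\rho^3=R$, we also have
\begin{equation}\label{eq:Taylor}
\Phi(p+Du)-\Phi(p)=\nabla\Phi(p)\cdot Du+\tfrac12Du\cdot SDu+\mathcal E(u),\qquad\nabla^j\mathcal E\ll_j1\quad(j\geq0).
\end{equation}

\subsection{Passing to a Fourier integral}

Fix smooth non-negative functions $W$ and $K$, supported in $[-1,1]^5$ and $[-1,1]$ respectively, with $W(0)>0$ and $\int K=1$. Write $u(n)=D^{-1}(n-p)$. The theorem will follow once we show that
\[
\mathcal N=\sum_{n\in\Z^5}W(u(n))\,A\,K\big(A(\Phi(n)-\Phi(p))\big)
\]
is positive. Fourier inversion gives
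\begin{equation}\label{eq:Fourier}
\mathcal N=\int_\R\widehat K(t/A)\Theta(t)\,dt,\qquad
\Theta(t)=\sum_{n\in\Z^5}W(u(n))\,e\big(t(\Phi(n)-\Phi(p))\big).
\end{equation}
We have $\Theta(t)\ll\rho^4M$ trivially, and $\widehat K$ decays faster than any power. The range $|t|>Y=A^7$ therefore contributes $O(1)$.

As in \cite{Go,BGHM}, we bound $\Theta(t)$ by the height of a lattice. Define
\begin{align*}
\Lambda_t&=\big\{\big(D^{-1}h,\ D(m+tSh)\big):h,m\in\Z^5\big\},\\
\Gamma_t&=\big\{\big(M^{-1}h,\ M(m+tSh)\big):h,m\in\Z^5\big\}.
\end{align*}

\begin{lemma}\label{lem:Weyl}
For all real $t$,
\[
\Theta(t)\ll(1+|t|)^6\rho^2M^{1/2}\alpha(\Lambda_t)^{1/2}.
\]
\end{lemma}

\begin{proof}
The Fourier transform of $W(u)e^{\pi|u|^2}e(t\mathcal E(u))$ has $L^1$ norm $O((1+|t|)^6)$. By \eqref{eq:Taylor} it is enough to bound, uniformly in $\xi\in\R^5$, the sum
\[
\vartheta=\sum_{n\in\Z^5}e^{-\pi|u(n)|^2}e\big(\tfrac t2n\cdot Sn+\xi\cdot n\big).
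\]
We square, write $h$ for the difference of the two variables, and apply Poisson summation in the other variable. This gives
\begin{align*}
|\vartheta|^2&\leq\sum_{h}e^{-\frac\pi2|D^{-1}h|^2}\Big|\sum_ne^{-2\pi|u(n+h/2)|^2}e(tn\cdot Sh)\Big|\\
&\leq\rho^4M\sum_{h,m}e^{-\frac\pi2|D^{-1}h|^2-\frac\pi2|D(m+tSh)|^2}.
\end{align*}
By Lemma \ref{lem:height}(2) the last sum is $O(\alpha(\Lambda_t))$.
\end{proof}

\subsection{Calculating the main term}

\begin{lemma}\label{lem:main}
We have
\[
\int_{|t|\leq t_0}\widehat K(t/A)\Theta(t)\,dt\gg\rho^2M.
\]
\end{lemma}

\begin{proof}
By Poisson summation,
\[
\Theta(t)=\rho^4M\sum_{m\in\Z^5}e(-m\cdot p)\int W(u)e(t\rho^2\Psi(u))\,e(-Dm\cdot u)\,du.
\]
For $|t|\leq t_0$ we have $|t|\rho^2\leq R^{1/12}$, while $|Dm|\geq R^{1/6}|m|$. Repeated integration by parts shows that the terms with $m\neq0$ contribute $O(1)$ in total.

Let $\sigma$ be the density of the image of the measure $W(u)\,du$ under $\Psi$. By \eqref{eq:Psi} we may use $\Psi$ as a coordinate in place of $u_5$. This shows that $\sigma$ has bounded support and bounded derivatives of each order, and that $\sigma(0)\gg1$. The term $m=0$ equals $\rho^4M\widehat\sigma(-t\rho^2)$. Since $\widehat K(t/A)=1+O(t_0)$ and $t_0\rho^2\to\infty$, the integral in the lemma is $\rho^2M(\sigma(0)+o(1))$.
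\end{proof}

\subsection{The minor arcs}

Put $Z=Y^{30}$. We split the remaining positive values of $t$ into
\[
\mathfrak m=\{t\in[t_0,Y]:\alpha(\Gamma_t)\leq M^5/Z\},\qquad\mathfrak M=[t_0,Y]\setminus\mathfrak m.
\]

\begin{lemma}\label{lem:minor}
We have
\[
\int_{\mathfrak m}\alpha(\Lambda_t)^{1/2}\,dt\ll M^{1/2}Y^{-1}.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:mean} twice. First take $k=5$, and let $t=j+s$ with $j\in\Z$ and $0\leq s\leq1$. The map $(x,y)\mapsto(Sx,y)$ sends $\Gamma_t$ to
\[
g_Mu_s\{(Sh,\ m+jSh):h,m\in\Z^5\}.
\]
The lattice in braces has $O(1)$ points in $[-1,1]^{10}$, uniformly in $j$, so its height is bounded. Summing over $j$ gives
\begin{equation}\label{eq:five}
\int_0^{Y+1}\alpha(\Gamma_t)^{2/5}\,dt\ll_\varepsilon R^\varepsilon Y.
\end{equation}

Now take $k=4$ and $r=\rho/M$. Consider an interval $I=[t_1,t_1+M^{-2}]$, and write $t=t_1+sM^{-2}$. A prime on a vector will denote its first four coordinates. As $(x,y)$ runs over $\Gamma_{t_1}$, the point $(x,y+sSx)$ runs over $\Gamma_t$. Hence
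\begin{equation}\label{eq:constant}
\alpha(\Gamma_t)\asymp\alpha(\Gamma_{t_1})\qquad(t\in I).
\end{equation}
In the same way, $\Lambda_t$ consists of the points
\begin{equation}\label{eq:point}
\big(x'/r,\ x_5,\ r(y'+s(Sx)'),\ y_5+s(Sx)_5\big).
\end{equation}
Because $S'$ has bounded inverse, $(Sx)_5=a\cdot(Sx)'+cx_5$ for some bounded $a\in\R^4$ and $c\in\R$. Define
\[
J(x,y)=\big((Sx)',\ x_5,\ y',\ y_5-a\cdot y'\big),\qquad(\xi,\zeta)=g_ru_sJ(x,y).
\]
Then the point \eqref{eq:point} equals
\[
\big(S'^{-1}\xi'-a\xi_5/r,\ \xi_5,\ \zeta',\ \zeta_5+a\cdot\zeta'/r+sc\xi_5\big).
\]
Here we have used $(Sx)'=S'(x'+ax_5)$, which holds by the symmetry of $S$. Both $J$ and this linear function of $(\xi,\zeta)$ are bounded and have bounded inverse. So $\alpha(\Lambda_t)\asymp\alpha(g_ru_sJ\Gamma_{t_1})$, and Lemma \ref{lem:mean} with \eqref{eq:constant} gives
\begin{equation}\label{eq:four}
\int_I\alpha(\Lambda_t)^{1/2}\,dt\ll_\varepsilon R^\varepsilon\int_I\alpha(\Gamma_t)^{1/2}\,dt.
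\end{equation}

Cover $[0,Y]$ by consecutive intervals of this length. If $I$ meets $\mathfrak m$, then \eqref{eq:constant} shows that
\[
\alpha(\Gamma_t)^{1/2}\ll(M^5/Z)^{1/10}\alpha(\Gamma_t)^{2/5}=M^{1/2}Y^{-3}\alpha(\Gamma_t)^{2/5}
\]
on all of $I$. We sum \eqref{eq:four} over these intervals and apply \eqref{eq:five}. The result is $O(R^{2\varepsilon}M^{1/2}Y^{-2})$, and we take $\varepsilon=\eta/2$.
\end{proof}

\subsection{The major arcs}

We first check that $tS'$ is close to a rational matrix when $t\in\mathfrak M$.

\begin{lemma}\label{lem:approx}
For each $t\in\mathfrak M$ there are an integer $1\leq q\leq Y^{O(1)}$ and a symmetric integer matrix $B$ such that every entry of
\[
E=qtS'-B
\]
is at most $Y^{O(1)}\rho^{-1}$ in absolute value.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:height}(2), there are $\gg M^5/Z$ vectors $h\in\Z^5\cap[-M,M]^5$ with $\|t(Sh)_i\|\leq1/M$ for every $i$. Fix $i\leq j\leq4$ and put $\beta=tS_{ij}$. Choosing the coordinates other than $h_j$ by the pigeonhole principle, we find $\gg M/Z$ integers $l\in[-M,M]$ for which $l\beta$ lies in one arc of length $2/M$ modulo $1$.

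Two of these integers differ by some $q_{ij}$ with $1\leq q_{ij}\ll Z$, and then $\nu=\|q_{ij}\beta\|\leq2/M$. Some residue class modulo $q_{ij}$ contains $\gg M/Z^2$ of them. As $l$ runs through this class in $[-M,M]$, the point $l\beta$ moves in steps of length $\nu$ and travels a total distance of at most $4$. If $\nu\neq0$, it therefore lands in the arc $O(1+1/(M\nu))$ times. Since $M/Z^2\to\infty$ when $\eta$ is small, we conclude that $\nu\ll Z^2/M^2=Z^2/\rho$. We take $q$ to be the product of the ten numbers $q_{ij}$, and $B$ to be the integer matrix nearest to $qtS'$.
\end{proof}

\begin{lemma}\label{lem:major}
We have
\[
\int_{\mathfrak M}\alpha(\Lambda_t)^{1/2}\,dt\ll M^{1/2}Y^{O(1)}R^{-1/48}.
\]
\end{lemma}

\begin{proof}
The entries of $B$ in Lemma \ref{lem:approx} are at most $Y^{O(1)}$ in size, so only $Y^{O(1)}$ pairs $(q,B)$ occur. It is enough to treat the values of $t$ belonging to one pair. Let $\mu_1,\dots,\mu_4$ be the eigenvalues of the symmetric matrix $E$.

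We count the points of $\Lambda_t$ in $[-1,1]^{10}$ by fixing $h_5$ and taking differences. This gives
\[
\alpha(\Lambda_t)\ll M\cdot\#\big\{h\in\Z^4:|h_i|\leq2\rho,\ \|t(S'h)_i\|\leq2/\rho\text{ for }i\leq 4\big\}.
\]
For each $h$ counted here, $Eh$ is within $O(q/\rho)$ of an integer vector. As $|Eh|\leq Y^{O(1)}$, there are $Y^{O(1)}$ choices for that vector. Once it is chosen, $h$ lies in a box with edges along the eigenvectors of $E$ and side lengths $O(\min(\rho,q/(\rho|\mu_i|)))$. A box with sides $L_i$ contains $O(\prod_i(1+L_i))$ integer points. Since $|\mu_i|\leq Y^{O(1)}/\rho$, we obtain
\begin{equation}\label{eq:majorbound}
\alpha(\Lambda_t)\ll\frac{Y^{O(1)}M\rho^4}{\prod_i(1+\rho^2|\mu_i|)}
\leq\frac{Y^{O(1)}M\rho^4}{\max\big(\rho^2\max_i|\mu_i|,\ \rho^8|\det E|\big)}.
\end{equation}

Next we show that $E$ is never very small. If $B_{11}=0$, then
\[
|E_{11}|=qt|S_{11}|\gg t_0=R^{-7/12}.
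\]
If $B_{11}\neq0$, then $1\leq|B_{11}|\leq R^{1/5}$ provided that $\eta$ is small. Since $S_{22}=\omega S_{11}$, the estimate \eqref{eq:dioph} gives
\[
|E_{22}-\omega E_{11}|=|\omega B_{11}-B_{22}|\gg R^{-1/2}.
\]
As $\omega$ is bounded, in both cases $\rho^2\max_i|\mu_i|\gg R^{1/12}$.

Finally, $\det E$ is a quartic polynomial in $t$ whose leading coefficient $q^4\det S'$ is $\gg1$ in size. If $\tau_1,\dots,\tau_4$ are the real parts of its roots, then $\rho^8|\det E|\gg\min_j|\rho^2(t-\tau_j)|^4$. By \eqref{eq:majorbound}, the pair $(q,B)$ contributes
\[
\ll M^{1/2}Y^{O(1)}\int_\R\max(R^{1/12},v^4)^{-1/2}\,dv\ll M^{1/2}Y^{O(1)}R^{-1/48}.\qedhere
\]
\end{proof}

\begin{remark}
In \cite{BG99,Go} these arcs are controlled by the irrationality of a fixed form, and the saving can be arbitrarily slow. Here the form at the point of tangency may well be rational. We use instead the freedom to choose $p$ after $R$ is given, and this is why the saving is a power.
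\end{remark}

We can now finish the proof. Take $\eta$ small enough that the bound in Lemma \ref{lem:major} is $O(M^{1/2}Y^{-1})$. We have $\widehat K(t/A)(1+|t|)^6\ll A^6$ and $\Theta(-t)=\overline{\Theta(t)}$. So Lemmas \ref{lem:Weyl}, \ref{lem:minor} and \ref{lem:major} give
\[
\int_{t_0\leq|t|\leq Y}|\widehat K(t/A)\Theta(t)|\,dt\ll A^6\rho^2MY^{-1}=\rho^2MA^{-1}.
\]
By \eqref{eq:Fourier} and Lemma \ref{lem:main}, it follows that $\mathcal N\gg\rho^2M$. There is thus an $n\in\Z^5$ with $|n-p|\ll\rho$ and $|\Phi(n)-\Phi(p)|\leq1/A$. Since $\Phi(p)\in R\Z$, Theorem \ref{thm:local} is proved.

\section{Proof of Theorem \ref{thm:gaps}}\label{Deduction}

The set $\Sigma_F=\{F=1\}$ is a compact connected smooth hypersurface. Its Gaussian curvature is non-zero at a point farthest from the origin. Let $\Sigma$ be a connected component of the open subset of $\Sigma_F$ on which the curvature is non-zero.

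Suppose that $\Sigma$ lies in the zero set of a non-zero polynomial $g(x)=\frac12x\cdot Lx+b\cdot x+c$, with $L$ symmetric. We show that $\Sigma_F$ is then an ellipsoid. Row and column operations give
\[
\det\begin{pmatrix}L&\nabla g(x)\\ \nabla g(x)^{T}&2g(x)\end{pmatrix}
=\det\begin{pmatrix}L&b\\ b^{T}&2c\end{pmatrix}=\Delta,
\]
say. At a point of $g=0$ where $\nabla g\neq0$, the curvature therefore has absolute value
\begin{equation}\label{eq:curvature}
|\Delta|\,|\nabla g|^{-d-1}.
\end{equation}
There are such points on $\Sigma$, since $\Sigma$ lies in no hyperplane. Hence $\Delta\neq0$, and then $\nabla g$ vanishes nowhere on the quadric. As $\Sigma$ is bounded, \eqref{eq:curvature} shows that its curvature is bounded away from zero. So $\Sigma$ is closed as well as open in $\Sigma_F$, and $\Sigma=\Sigma_F$. Thus $\Sigma_F$ is a compact component of a non-singular quadric, which makes it an ellipsoid.

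If $\Sigma_F$ is not an ellipsoid, then Theorem \ref{thm:local} applies to $\Sigma$. Since $F$ is Lipschitz, for every large $R$ there is an $x\in\Z^d$ with $F(x)=R+O(R^{-1-\delta})$, and so
\[
F(x)^2=R^2+O(R^{-\delta}).
\]
Taking $R^2=(\lambda_n+\lambda_{n+1})/2$ proves (1).

For (2), it remains to consider an even $F$ for which $\Sigma_F$ is an ellipsoid. The ellipsoid is then centred at the origin, so $F^2$ is a positive definite quadratic form. If this form is a multiple of a rational one, its values lie in an arithmetic progression and the gaps are bounded below. If it is not, then \eqref{eq:DL} holds by G\"otze's theorem \cite{Go}. This proves Theorem \ref{thm:gaps}.

\section{Examples and limitations}\label{Examples}

Smoothness is needed only on a piece of the unit sphere. For $1<p<\infty$ with $p\neq2$, the part of $\sum|x_i|^p=1$ in the open positive orthant has non-zero curvature, which tends to $0$ or $\infty$ at the boundary. By \eqref{eq:curvature} it lies in no quadric. The bound of Theorem \ref{thm:gaps}(1) therefore holds for these $\ell^p$ norms.

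Irrational ellipsoids cannot be included in Theorem \ref{thm:gaps}(1). Take $F^2=x_1^2+\dots+x_{d-1}^2+\beta x_d^2$ with $\beta>1$. If $|\beta-a/q|\leq1/(4qX)$, then every value up to $X$ lies within $1/(4q)$ of $q^{-1}\Z$. When $\beta$ is a Liouville number, $X$ can be an arbitrarily large power of $q$, so the gaps do not decay like any power.

The assumption that $F$ is even cannot be dropped from Theorem \ref{thm:gaps}(2). Let $F=1$ be the sphere of radius $1$ centred at $c=(\frac12,0,\dots,0)$, so that $F^2$ is not a quadratic form. For an odd integer $R$ and $x\in\Z^d$, the number
\[
|x-Rc|^2-R^2=|x|^2-Rx_1-\tfrac34R^2
\]
is at least $\frac14$ in absolute value. Hence $|F(x)^2-R^2|\gg1$, and the gaps do not tend to zero.

The exponent $\delta$ cannot be made to grow without bound with the dimension. A gauge which depends only on $x_1$ and $x_2^2+\dots+x_d^2$ takes $O(R^3)$ values up to $R$, so $\delta\leq1$ for every $d$.

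When $d=2$ there are only $O(R^2)$ values up to $R$, and \eqref{eq:DL} fails for every $F$. We leave the cases $d=3,4,5$ open. For $d=5$ our box would contain about $\rho^3M$ integer points. The main term $\rho M=R^{1/2}$ would then be smaller than $(\rho^3M)^{1/2}=R^{7/12}$, so square-root cancellation in $\Theta(t)$ would not be enough.

\end{document}
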